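\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}{\Large\bf The Kardar--Parisi--Zhang equation for the free boundary of\\[2mm] a diffusive logistic model in a random environment}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\noindent{\bf Abstract.} We study the diffusive logistic equation with a Stefan free boundary in the plane. The growth rate is $1+\ep\xi$, where $\xi$ is a fixed random landscape with finite range of dependence. For an initially straight front we determine the law of its position, up to an error $o(1)$, after it has travelled a distance of order $\ep^{-4}$. On the transversal scale $\ep^{-2}$, the centred front converges as $\ep\to0$ to the Hopf--Cole solution of the Kardar--Parisi--Zhang equation, with coefficients given explicitly by the semi-wave. Letting the rescaled distance tend to infinity afterwards gives the exponent $1/3$ and the Tracy--Widom law for the arrival time of the species.
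\end{quote}

\section{Introduction}

A population that invades a patchy landscape does not keep a straight edge. It gains ground in good patches and loses ground in poor ones, while dispersal along the edge evens out these differences. To predict when the species reaches a given place, one has to know how these effects add up over long distances.

Du \& Lin \cite{DLin} introduced a model in which the edge is an unknown of the problem. The density solves $u_t-d\Delta u=au-bu^2$ in the occupied region, whose boundary moves by a Stefan condition. Time-periodic heterogeneous coefficients were treated by Du, Guo \& Peng \cite{DGP} under radial symmetry. Wang \cite{Wang} allowed $a$ to change sign on a half-line. He obtained a spreading-vanishing dichotomy, sharp criteria, and bounds for the speed in terms of the lower and upper limits of the coefficients at infinity. He also stressed that this model, unlike the Cauchy problem, says exactly where the front is.

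Later work has located the front in two situations. In one dimension, the speed exists in space-time periodic media \cite{DDL}, semi-waves exist in almost periodic media \cite{Liang}, and the position is known up to $o(1)$ in time-periodic media \cite{DuMa}. In higher dimensions, the shape and position of the front have been described for homogeneous media \cite{DMW,DMZ,DDG}. Neither situation shows how a heterogeneous landscape deforms a front.

Here we answer this question for weak random heterogeneity in the plane. Write $p=(x,y)$, and choose units in which $d$, $b$ and the mean of $a$ equal $1$. The problem is
\begin{equation}\label{1.1}
\begin{cases}
u_t-\Delta u=u\,(1+\ep\xi(p)-u), & t>0,\ p\in\Omega(t),\\
u=0,\quad u_t=\mu|\nabla u|^2, & t>0,\ p\in\partial\Omega(t),\\
u(0,p)=q(-x), & p\in\Omega(0)=\{x<0\}.
\end{cases}
\end{equation}
The constant $\mu>0$ is arbitrary, and $(c,q)$ is the semi-wave of \cite{DLin,BDK}, that is, the unique pair with $c>0$ and
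\[
q''-cq'+q(1-q)=0,\quad q'>0\ \text{ on }[0,\infty),\qquad q(0)=0,\quad \mu q'(0)=c,\quad q(\infty)=1 .
\]
Our assumption on the landscape is the following.
\begin{quote}
{\bf(H)} $\xi(p)=\Xi(\Pi-p)$, where $\Pi$ is a homogeneous Poisson point process in $\R^2$. The measurable function $\Xi$ depends only on the points in a disc $\{|p|\le r_0\}$, is invariant under the reflection $y\mapsto-y$, and has mean zero. The field $\xi$ is smooth, and $\xi$ and each of its derivatives are bounded uniformly over all configurations.
\end{quote}
For example, place a disc at each point of $\Pi$, mollify the indicator function of their union with a radial kernel of compact support, and subtract the mean. Put
\begin{equation}\label{1.2}
\nu=\frac{\int_0^\infty q'^2e^{-cz}dz}{q'(0)^2+c\int_0^\infty q'^2e^{-cz}dz},\qquad
\beta=\frac{\int_0^\infty qq'e^{-cz}dz}{q'(0)^2+c\int_0^\infty q'^2e^{-cz}dz},
\end{equation}
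and $\kappa=1/(2\nu)$, $\sigma^2=\int_{\R^2}\E[\xi(0)\xi(p)]\,dp$. Let $\dot W$ be space-time white noise and $\cZ$ the It\^o solution of
\begin{equation}\label{1.3}
\cZ_s=\nu\cZ_{YY}+\kappa\beta\sigma\,\cZ\dot W,\qquad \cZ(0,\cdot)=1 .
\end{equation}
It is continuous and strictly positive \cite{Mu}. By definition, $\mathfrak h=2\nu\log\cZ$ is the Hopf--Cole solution of the Kardar--Parisi--Zhang (KPZ) equation
\[
\mathfrak h_s=\nu\mathfrak h_{YY}+\tfrac12\mathfrak h_Y^2+\beta\sigma\dot W,\qquad \mathfrak h(0,\cdot)=0 .
\]
Let $\tau_\ep(p)=\inf\{t\ge0:u(t,p)>0\}$ be the arrival time of the species at $p$. The main result, Theorem \ref{th5.1}, is that for suitable deterministic speeds $c_\ep\to c$,
\[
c\Big(\frac{\ep^{-4}s}{c_\ep}-\tau_\ep(\ep^{-4}s,\ep^{-2}Y)\Big)\ \longrightarrow\ \mathfrak h(s,Y)\qquad\text{in law, as }\ep\to0 .
\]
The arrival time is centred but not rescaled, and the correlation length of the landscape stays comparable with the width of the front. At the same distance, speed bounds based on the extreme values of the growth rate, as in \cite{DGP,Wang}, leave an uncertainty of order $\ep^{-3}$.

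The KPZ equation was proposed in \cite{KPZ} as the general law of a randomly growing interface. Its deterministic part is the formal phase equation of Kuramoto \cite{Ku}, and its relevance to reaction fronts in random media has long been argued in physics; see for example \cite{Pro}. Rigorous derivations exist for exclusion processes \cite{BG,DT}, for directed polymers \cite{AKQ}, and for models that are given from the outset as an evolution law for a height function \cite{HQ,HX,AC}. For reaction-diffusion fronts in random media there are laws of large numbers \cite{LZ} and, in one dimension, Gaussian limit theorems \cite{No}. We know of no earlier derivation of the KPZ equation for a reaction-diffusion free boundary in a frozen random medium.

Several ideas are borrowed. The use of the Hopf--Cole transform with a martingale problem is due to Bertini \& Giacomin \cite{BG}, and its use when the transform is not exact to Dembo \& Tsai \cite{DT}. That terms of degree four are critical at weak noise, and only shift the speed, is a feature of the work of Adhikari \& Chatterjee \cite{AC}. We also use Gordin's martingale decomposition \cite{Go} and barriers of Fife--McLeod type \cite{FM}.

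Section 2 derives a nonlocal equation for the front and shows that its approximate solutions locate the true free boundary. Section 3 constructs an approximate solution that depends on the landscape only a short way ahead. Section 4 brings its exponential into the form of a stochastic heat equation and proves the long time estimates. The limit theorem is proved in Section 5, and Section 6 discusses its scope.

\section{Global solution and an equation for the front}

By \cite[Section 2]{DDG}, problem (\ref{1.1}) has a unique global weak solution, and a bounded weak subsolution lies below a bounded weak supersolution. The solution is continuous \cite{DiB}. An integration by parts shows that the functions in the next lemma are weak super- and subsolutions. We need nothing else about $u$; in particular, no regularity of its free boundary is used.

\begin{lem}[Comparison principle]\label{l2.1}
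Let $z$ be smooth on $[0,T]\times\R^2$ with $\nabla z\ne0$. Let $w$ be bounded and smooth on $\{z\ge0\}$, positive on $\{z>0\}$ and zero elsewhere. If
\[
w_t-\Delta w\ge w(1+\ep\xi-w)\ \text{ in }\{z>0\},\qquad z_t\ge\mu\nabla w\cdot\nabla z\ \text{ on }\{z=0\},\qquad w(0,\cdot)\ge u(0,\cdot),
\]
then $w\ge u$. If these three inequalities are reversed, then $w\le u$.
\end{lem}

We look for approximate solutions of the form
\[
U(x,y,z)=q(z)+V(x,y,z),\qquad z=ct-x+H(x,y),\qquad V|_{z=0}=0 .
\]
The corresponding arrival time is $(x-H)/c$. Let $\nabla$ and $\Delta$ act on $(x,y)$, and set
\[
\cL=c\partial_z-(\partial_x-\partial_z)^2-\partial_y^2-(1-2q),\qquad \cL_0=c\partial_z-\partial_z^2-(1-2q).
\]
The differential equation and the Stefan condition in (\ref{1.1}) become
\begin{gather}
\cL V=U_z\Delta H+2\nabla H\cdot\nabla U_z+(|\nabla H|^2-2H_x)U_{zz}+\ep\xi U-V^2,\label{2.1}\\
\mathsf b:=\frac{U_z|_{z=0}}{q'(0)}\big((1-H_x)^2+H_y^2\big)-1=0.\label{2.2}
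\end{gather}

Let $\mathcal C$ denote the smooth functions on $\R^2$, or on $\R^2\times[0,\infty)$, that are bounded together with every derivative. Put
$\|F\|_{j,r}=\max_{|\gamma|\le j}\sup\,(1+|p|)^{-r}|\partial^\gamma F|$.
A linear operator $T$ on $\mathcal C$ is called {\it local} if it commutes with translations in $p$ and, for all $j,r$, there is $j'$ with $\|TF\|_{j,r}\le C\|F\|_{j',r}$. On $\R^2$ these are the convolutions with rapidly decreasing distributions, or equivalently the Fourier multipliers whose symbols are smooth with polynomially bounded derivatives. A {\it local form} is a multilinear expression built from local operators and pointwise products.

\begin{lem}\label{l2.2}
For $F\in\mathcal C$, the problem $\cL V=F$, $V|_{z=0}=0$ has a unique bounded solution, and $F\mapsto V$ is local. There is $\gamma_0>0$ such that the Dirichlet resolvent $(s+\cL_0)^{-1}$, acting on bounded functions, exists and is analytic for ${\rm Re}\,s>-\gamma_0$.
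\end{lem}

\pf We have $\cL_0q=q^2$ and $\cL_0q'=0$, and $\cL_0(1-e^{-z})>0$ near $z=0$. Hence, for small $\gamma_1>0$, the function $\omega=q+q'+\gamma_1(1-e^{-z})$ lies between positive constants and satisfies $\cL_0\omega\ge\gamma_0\omega$ for some $\gamma_0>0$. The Dirichlet semigroup of $\cL_0$ therefore has norm at most $Ce^{-\gamma_0t}$ in $L^\infty$, which gives the last assertion.

In the variables $t'=(x+z)/c$, $y$, $z$ we have $\cL=\partial_{t'}-\partial_y^2+\cL_0$. So existence, uniqueness and the maximum principle for bounded solutions follow from the same decay. For large $R$, the function $\omega_r=\omega(z)(R^2+|p|^2)^{r/2}$ satisfies $\cL\omega_r\ge\frac12\gamma_0\omega_r$. Thus $\|V\|_{0,r}\le C\|F\|_{0,r}$, and interior and boundary Schauder estimates bound the derivatives. \eop

Give degree one to $\nabla H$ and to $\ep\xi$. For $k=1,\dots,4$, define $V_k$ by Lemma \ref{l2.2}, taking for $F$ the terms of degree $k$ on the right of (\ref{2.1}). These involve only $V_1,\dots,V_{k-1}$. From now on $V=V_1+\dots+V_4$. Then (\ref{2.1}) holds up to finitely many local forms of degree at least five in $(\nabla H,\ep\xi)$, and $\mathsf b$ is a finite sum of local forms of positive degree.

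\begin{lem}\label{l2.3}
There is a local operator $\mathcal E$, with a local inverse, such that up to local forms of degree at least five
\begin{equation}\label{2.3}
\mathcal E\,\mathsf b=-(\partial_x+\Lambda)H+\cN(\nabla H,\ep\xi).
\end{equation}
The operators $\Lambda$ and $\cN$ have the following properties.

{\rm(i)} $\Lambda$ is a Fourier multiplier in $y$. Its symbol is smooth, real and even, with $\Lambda(l)\ge\nu l^2/2$, $\Lambda(l)=\nu l^2+O(l^4)$, and $\Lambda(l)=\nu l^2$ for $|l|\ge1$.

{\rm(ii)} $\cN$ is a sum of local forms of degrees one to four, and commutes with the reflection $y\mapsto-y$ of $(H,\xi)$. Its part of degree one is $\ep\cB\xi$, where $\cB1=\beta$. Its part of degree two takes the value $\frac12$ at $\nabla H\equiv(0,1)$, $\xi\equiv0$.
\end{lem}

\pf First let $\xi=0$ and $H=e^{ikx+ily}$. Since $\cL(Hq')=-q'\Delta H+2q''H_x$, we have $\cL(V_1+Hq')=0$. Therefore $V_1+Hq'=He^{ikz}q'\phi(z)$, where $q'\phi$ is bounded and
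\[
(\varrho\phi')'=s\varrho\phi,\qquad \phi(0)=1,\qquad \varrho=q'^2e^{-cz},\qquad s=ick+l^2 .
\]
Put $\mathsf n(s)=-\phi'(0)$. By (\ref{2.2}), the part of $\mathsf b$ that is linear in $H$ has symbol $-\mathsf a$, where $\mathsf a(k,l)=ik+\mathsf n(ick+l^2)$.

As $(1,0)$ is a saddle point for $(q,q')$, we have $|q''|\le Cq'$. So we may test the equation for $\phi$ with $\bar\phi$ and with $1$:
\[
\varrho(0)\mathsf n(s)=\int_0^\infty\varrho\,(|\phi'|^2+s|\phi|^2)\,dz=s\int_0^\infty\varrho\phi\,dz .
\]
The first equality and $\phi(0)=1$ give $|{\rm Im}\,\mathsf a|\ge|k|$ and ${\rm Re}\,\mathsf a\ge C^{-1}\min\{l^2,1\}$. Since $q'\phi=q'-s(s+\cL_0)^{-1}q'$, the function $\mathsf n$ is analytic near $0$ and real for real $s$. The second equality gives $\mathsf n(0)=0$ and $\mathsf n'(0)=I:=\int\varrho/\varrho(0)$.

By the implicit function theorem, near the origin $\mathsf a$ is the product of a factor $ik+\Lambda(l)$ and an analytic function equal to $1+cI$ at $0$. Here $\Lambda$ is real and even, and $\Lambda(l)=\nu l^2+O(l^4)$ because $\nu=I/(1+cI)$. Extend $\Lambda$ from a small neighbourhood of $0$ so that (i) holds, and let $\mathcal E$ have the symbol $(ik+\Lambda(l))/\mathsf a$. The lower bounds on $\mathsf a$ show that $\mathcal E$ and $\mathcal E^{-1}$ are local. Define $\cN$ by applying $\mathcal E$ to the other terms of $\mathsf b$ of degree at most four. This gives (\ref{2.3}), and every step commutes with the reflection.

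It remains to compute the two constants. If $w$ is bounded, $\cL_0w=F$ and $w(0)=0$, then $w'(0)q'(0)=\int Fq'e^{-cz}dz$. Taking $F=q$ gives $\cB1=\beta$. For $\nabla H\equiv(0,1)$ and $\xi\equiv0$ we have $V_1=0$ and $\cL_0V_2=q''$. The quadratic part of $\mathsf b$ is then
\[
1+q'(0)^{-2}\int_0^\infty q''q'e^{-cz}dz=\tfrac12(1+cI),
\]
and $\mathcal E$ divides constants by $1+cI$. \eop

\begin{prop}\label{p2.1}
There is an integer $J_0$ such that the following holds for every $X>0$ and all small $\ep$. Let $H\in\mathcal C$ satisfy $\|\nabla H\|_{C^{J_0}(\R^2)}\le\ep^{0.9}$, $|H|\le\ep^{0.7}$ for $x\le1$, and
\[
\|(\partial_x+\Lambda)H-\cN(\nabla H,\ep\xi)\|_{C^{J_0}(D)}\le\ep^{4.5},\qquad D=\{-\ep^{-1/5}\le x\le3X\ep^{-4},\ |y|\le\tfrac13\ep^{-5}\}.
\]
Then $|c\tau_\ep-x+H|\le C\ep^{1/4}$ for $0\le x\le X\ep^{-4}$ and $|y|\le\ep^{-4}$.
\end{prop}

\pf If $J_0$ is large, then $V=O(\ep^{0.9})$ in $C^2$, and hence $U=(1+O(\ep^{0.9}))q$. The error in (\ref{2.1}) is $O(\ep^{4.5})$ everywhere, and $\mathsf b=O(\ep^{0.9})$ everywhere. By (\ref{2.3}) and the locality of $\mathcal E^{-1}$, we have $\mathsf b=O(\ep^{4.5})$ on
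$D'=\{-3\le x\le\frac52X\ep^{-4},\ |y|\le\frac14\ep^{-5}\}$.

For $0\le ct\le2X\ep^{-4}$ and a small constant $\gamma>0$, set
\begin{gather*}
\vartheta=\gamma t+\gamma^2\big(\sqrt{1+y^2}-\tfrac14\ep^{-5}\big),\qquad
\eta=\ep^{17/4}+\ep^{1/2}e^{-\gamma t}+\frac{\ep^{1/2}}{1+e^{-\vartheta}},\\
\zeta=\ep^{1/2}+3c\Big(\ep^{17/4}t+\frac{\ep^{1/2}}\gamma\big(1-e^{-\gamma t}+\log(1+e^\vartheta)\big)\Big).
\end{gather*}
Then $\zeta_t=3c\eta$ and $|\zeta_y|+|\zeta_{yy}|+|\eta_t|+|\eta_y|+|\eta_{yy}|\le C\gamma\eta$. Define
\[
z^\pm=ct-x+H\pm\zeta,\qquad w^\pm=(1\pm\eta)U(x,y,z^\pm)\ \text{ on }\{z^\pm\ge0\},\qquad w^\pm=0\ \text{ elsewhere}.
\]
In $\{z^\pm>0\}$ we find
\[
w^\pm_t-\Delta w^\pm-w^\pm(1+\ep\xi-w^\pm)=\pm\eta\,(3cq'+q^2)+O(\gamma\eta+\ep^{1/2}\eta+\ep^{4.5}).
\]
Since $\inf(3cq'+q^2)>0$, this has the sign $\pm$ when $\gamma$ and $\ep$ are small. On $\{z^\pm=0\}$,
\[
z^\pm_t-\mu\nabla w^\pm\cdot\nabla z^\pm=\pm2c\eta+O(|\mathsf b|+\gamma\eta).
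\]
If $\vartheta\ge0$, then $\eta\ge\ep^{1/2}/2$. If $\vartheta<0$, then $\zeta\le1$ and the point lies in $D'$. In both cases $\mathsf b=o(\eta)$, so this expression also has the sign $\pm$.

At $t=0$ we have $\eta,\zeta\ge\ep^{1/2}$, and so $w^-\le q(-x)\le w^+$, where $q$ is extended by zero. Lemma \ref{l2.1} gives $w^-\le u\le w^+$. Since $\zeta\le C\ep^{1/4}$ for $|y|\le\ep^{-4}$, the assertion follows. \eop

\section{Preliminaries}

Fix $X>0$ and a small $\delta>0$, and put
\[
m=\lceil\ep^{-\delta}\rceil,\qquad \alpha=\ep^{0.999},\qquad S=\lceil\ep^{-1/5}\rceil,\qquad L=\lceil\ep^{-5}\rceil,\qquad \bar n=\lceil3X\ep^{-4}/m\rceil .
\]
We write $a\lesssim b$, or $a=O_*(b)$, if $|a|\le Cm^{C'}b$, where $C$ may depend on $\delta$ and $X$ but the exponent $C'$ depends on neither. In particular $\log(1/\ep)\lesssim1$. Only finitely many exponents $C'$ occur, and $\delta$ is chosen so that $C'\delta<10^{-4}$ for all of them.

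Let $\Pi_L$ be the $L$-periodic extension in $y$ of $\Pi\cap\{-L/2\le y<L/2\}$. It is a Poisson process on a cylinder. Until the last step of Section 5, $\xi$ denotes the landscape generated by $\Pi_L$, and $H$ and the functions derived from it are $L$-periodic in $y$.

By Lemma \ref{l2.3}(i), for $t\ge1$ the kernel of $e^{-t\Lambda}$ is $t^{-1/2}k_t(y/\sqrt t)$, where $k_t$ is even and bounded in the Schwartz class. In that class it differs from the corresponding Gaussian by $O(1/t)$. For $t\le1$ the kernel is a measure with bounded moments. We set
\[
P=e^{-m\Lambda},\qquad G=e^{m\nu\partial_y^2},\qquad (\cK F)(x)=\int_{-\infty}^xe^{-(x-x')\Lambda}F(x')\,dx' .
\]

Next we truncate $\cN$. Let $\chi_m=\chi(\cdot/m)$, where $\chi$ is a smooth radial function, equal to $1$ for $|p|\le1/40$ and to $0$ for $|p|\ge1/20$. Let $\rho_m=m^2\rho(m\,\cdot)$, where $\rho\in C_c^\infty$ is radial, has integral one, and has vanishing moments of orders $1,\dots,\lceil5/\delta\rceil$. Replace each form $T$ in $\cN$ by the translation invariant form with
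\[
T_m(F_1,\dots,F_k)(0)=T\big(\chi_m(\rho_m*F_1),\dots,\chi_m(\rho_m*F_k)\big)(0).
\]
By locality, for every $j$ there is $j'$ such that
\begin{equation}\label{3.1}
\|(T-T_m)(F_1,\dots,F_k)\|_{C^j}\le C\ep^5\prod_i\|F_i\|_{C^{j'}} .
\end{equation}
The kernel of $T_m$ is $T(\chi_m\rho_m(\cdot-p_1),\dots,\chi_m\rho_m(\cdot-p_k))(0)$. It is smooth, supported in $|p_i|\le m/10$, and its $C^2$ norm is $\lesssim1$. Hence
\begin{equation}\label{3.2}
\|T_m(F_1,\dots,F_k)\|_{C^{j+2}}\lesssim\prod_i\|F_i\|_{C^j},
\end{equation}
with an exponent independent of $j$. After multiplying the forms of degrees one and two by constants $1+O(\ep^5)$, we obtain $\cN_m$ and $\cB_m$ for which Lemma \ref{l2.3}(ii) holds exactly. Fix an integer $J$, large in terms of $J_0$ and $\delta$.

The equation $(\partial_x+\Lambda)H=\cN_m(\nabla H,\ep\xi)$ looks ahead in $x$. We solve it approximately, one block of length $m$ at a time. Take a smooth $\theta$, supported in $[-1,1]$, with $\sum_j\theta(\cdot-j)=1$. Put $\theta_j=\theta(x/m-j)$ and $\Theta_j=\sum_{i\ge j}\theta_i$. For $j\ge-2S$ define recursively
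\begin{gather*}
H_j=\cK\sum_{-2S\le i<j}\theta_i\Phi_i,\qquad \Psi_j(F)=H_j+\cK\big(\Theta_j\,\cN_m(\nabla F,\ep\xi)\big),\\
H_j^*=\Psi_j^4(H_j),\qquad \Phi_j=\cN_m(\nabla H_j^*,\ep\xi).
\end{gather*}
Finally let
\[
H=H_{\bar n+50},\qquad h_n(y)=H(nm,y),\qquad v_n=\partial_yh_n,\qquad \cF_n=\sigma\big(\Pi_L\cap\{x<(n+2)m\}\big).
\]
Each use of $\cN_m$ looks ahead by at most $m/10$, and $\cK$ does not look ahead. Hence $\theta_n\Phi_n$ and $h_n$ are $\cF_n$-measurable. Also $h_n=0$ for $n<-2S$.

\begin{lem}\label{l3.1}
Let $n\le\bar n$, and suppose that $\|v_k\|_\infty\le\alpha$ for all $k\le n$. Then $\nabla H=O_*(\alpha)$ in $C^{J-1}(\{x\le(n+20)m\})$, and in $C^J(\{x\le(n+20)m\})$
\begin{equation}\label{3.3}
(\partial_x+\Lambda)H=\Theta_{-2S}\,\cN_m(\nabla H,\ep\xi)+O_*(\alpha^5)=\ep\,\Theta_{-2S}\,\cB_m\xi+O_*(\alpha^2).
\end{equation}
If $n=\bar n$, the bound on $\nabla H$ holds in the whole plane.
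\end{lem}

\pf We show by induction on $j\le n+50$ that $\|\theta_j\Phi_j\|_{C^J}\le\alpha$. Assume this for the indices below $j$. For $x\le(j+20)m$, let $k=\min\{\lfloor x/m\rfloor-1,\,j-50\}$. Then $k\le n$, $m\le x-km\le70m$, and
\[
H_j(x)=e^{-(x-km)\Lambda}h_k+\int_{km}^xe^{-(x-x')\Lambda}\sum_{i<j}\theta_i\Phi_i(x')\,dx'.
\]
Derivatives in $x$ can be moved onto $\theta_i\Phi_i$, and the resulting boundary terms are smoothed by $e^{-(x-km)\Lambda}$. Thus $\nabla H_j=O_*(\alpha)$ in $C^{J-1}$ for $x\le(j+20)m$. By (\ref{3.2}), the same is true of the four iterates, on half-planes that shrink by $m/10$ each time. Hence $\Phi_j=\ep\cB_m\xi+O_*(\alpha^2)$ in $C^J$ on the support of $\theta_j$. Since $\|\cB_m\xi\|_{C^J}\le C$, the induction closes.

The only form of degree one in $\cN_m$ does not contain $\nabla H$. So if $\nabla F$ and $\nabla F'$ are $O_*(\alpha)$ and $x_0\le(j+19)m$, then (\ref{3.2}) gives
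\[
\|\nabla(\Psi_jF-\Psi_jF')\|_{C^{J-1}(x\le x_0)}\lesssim\alpha\,\|\nabla(F-F')\|_{C^{J-1}(x\le x_0+m/10)} .
\]
It follows that $\nabla(\Psi_jH_j^*-H_j^*)=O_*(\alpha^5)$ for $x\le(j+15)m$. By definition $\Psi_{j+1}H_j^*=\Psi_jH_j^*$, so $H_j^*$ is a fixed point of $\Psi_{j+1}$ up to the same error. Four applications of the last inequality give $\nabla(H_{j+1}^*-H_j^*)=O_*(\alpha^5)$ for $x\le(j+10)m$.

Finally, $H=H_{j+3}^*$ for $x\le(j+2)m$. Hence $\Phi_j=\cN_m(\nabla H,\ep\xi)+O_*(\alpha^5)$ on the support of $\theta_j$, and (\ref{3.3}) follows. The last assertion holds because the forcing of $H$ vanishes for $x\ge(\bar n+50)m$ and $e^{-t\Lambda}$ is uniformly bounded on $L^\infty$. \eop

We now introduce the expressions that occur in the evolution of $h_n$. Let $\Pi_{n,y}=\Pi_L-(nm,y)$. An {\it observable of type} $(i,j)$ and {\it degree} $i+j$ is a finite sum of terms
\begin{equation}\label{3.4}
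O_n(y)=\ep^i\int X_\lambda(\Pi_{n,y})\prod_{k=1}^jv_{n-r_k}\big(y+y_k(\lambda)\big)\,dK(\lambda).
\end{equation}
Here $K$ is a finite deterministic signed measure on a parameter space, and the {\it delays} $r_k\ge0$ are bounded integers. We require that $|X_\lambda|\le1$, and that $X_\lambda$ depend only on those points in $\{-Cm<x<3m\}$ that lie in a union of $i$ discs of radius $r_0$, determined by $\lambda$. We also require $X_\lambda=1$ if $i=0$, and $\E X_\lambda=0$ if $i=1$. Set
\[
\|O\|_r=\int\Big(1+\sum_k|y_k|\Big)^rd|K|,\qquad |O|=\ep^i\alpha^j\|O\|_0 .
\]
We call $O$ {\it short} if $\|O\|_r\lesssim1$ for each fixed $r$; only boundedly many $r$ will be used. Products of observables are observables, and products of short ones are short. The {\it mass} of $O$ is $\int\E X_\lambda\,dK$. We call $O$ {\it centred} if $\E X_\lambda=0$ for all $\lambda$, and a {\it martingale observable} if $\E[X_\lambda(\Pi_{n,y})\mid\cF_n]=0$ for all $\lambda$.

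Reflecting $\Pi_L$ and the $h_k$ in $y$ turns $v_k(y)$ into $-v_k(-y)$. We call $O$ {\it even} or {\it odd} if this operation turns $O_n(y)$ into $O_n(-y)$ or $-O_n(-y)$, for arbitrary functions $v_k$. By {\bf(H)}, an even observable with $j$ odd has mass zero, and so does an odd observable with $j=0$.

\begin{lem}\label{l3.2}
Under the hypothesis of Lemma \ref{l3.1}, and for $n\ge-S$,
\begin{equation}\label{3.5}
h_{n+1}=Ph_n+f_n+F_n+O_*(\alpha^5)\quad\text{in }C^1,\qquad f_n=\ep\int_{nm}^{(n+1)m}e^{-((n+1)m-x)\Lambda}\cB_m\xi(x)\,dx .
\end{equation}
Here $f$ is a short even observable of type $(1,0)$, and $F$ is a sum of short even observables of degrees two to four, whose part of type $(0,2)$ has mass $m/2$. The derivatives $\partial_yf$ and $\partial_yF$ are sums of short odd observables of the same types.
\end{lem}

\pf Integrate (\ref{3.3}) from $nm$ to $(n+1)m$. In the forms of degree at least two, express each factor $\nabla H$ by Duhamel's formula started at $(n-2)m$. The free part is
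\[
\nabla e^{-t\Lambda}h_{n-2}=\big(-\Lambda\partial_y^{-1}e^{-t\Lambda}v_{n-2},\ e^{-t\Lambda}v_{n-2}\big),\qquad t\ge m.
\]
Both components are convolutions of $v_{n-2}$ with kernels whose moments are $\lesssim1$, and their integrals are $0$ and $1$. The forced part is a term linear in $\ep\xi$, plus forms of degree at least two. In these we substitute again, starting at $(n-4)m$, and so on. After at most four rounds, every term that still contains $\nabla H$ has degree at least five. All derivatives are put on the smooth kernels of $\cN_m$. The mass and the parities follow from Lemma \ref{l2.3}(ii). \eop

We use McDiarmid's inequality \cite{McD} in the following form. If a function of independent variables changes by at most $c_i$ when the $i$-th variable is changed, then its centred version is sub-Gaussian with variance proxy at most $\sum c_i^2$. Apply this to the restrictions of $\Pi_L$ to unit squares, and use the Cauchy--Schwarz and Minkowski inequalities. Integrals in $y$ are taken over one period. We obtain three estimates.

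\begin{itemize}
\item[(C1)] For deterministic $w$, the integral $\int w\xi\,dp$ is sub-Gaussian with proxy $C\|w\|_{L^2}^2$.
\item[(C2)] Let $M$ be a martingale observable and $w$ be $\cF_n$-measurable. On the event that $\|v_k\|_\infty\le\alpha$ for all $k\le n$, the integral $\int wM_n\,dy$ is, given $\cF_n$, centred and sub-Gaussian with proxy $Cm|M|^2\|w\|_{L^2}^2$.
\item[(C3)] The same holds, with proxy $Cm\|w\|_{L^2}^2$, for
\[
g_n(y)=\int_\R\big(\E[\xi(x,y)\mid\cF_{n+1}]-\E[\xi(x,y)\mid\cF_n]\big)\,dx .
\]
\end{itemize}

\section{Hopf--Cole transformation and long time estimates}

Let $e_\ep=e_2\ep^2+e_3\ep^3+e_4\ep^4$, with deterministic coefficients chosen below, and put
\[
Z_n=\exp(\kappa h_n-ne_\ep),\qquad\text{so that}\qquad \partial_yZ_n=\kappa v_nZ_n .
\]
We work under the two conditions
\begin{equation}\label{4.1}
\|v_k\|_\infty\le\alpha,\qquad \|P^Sv_k\|_\infty\le\ep^{1.04}.
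\end{equation}
If they hold for all $k<n$, then (\ref{3.3}) gives, for $1\le s\le3S$,
\begin{equation}\label{4.2}
v_n=P^sv_{n-s}+\Gamma_n^s+O_*(S\alpha^2),\qquad
\Gamma_n^s=\ep\,\partial_y\int_{(n-s)m}^{nm}e^{-(nm-x)\Lambda}\Theta_{-2S}\cB_m\xi\,dx .
\end{equation}
For $n\ge-S$ we have $\Gamma_n^S=\sum_{k<S}P^k\partial_yf_{n-1-k}$.

The next proposition is the main step. The constants $e_2,e_3,e_4$ may depend on $\ep$, but not on $X$.

\begin{prop}\label{p4.1}
One can choose $e_2,e_3\lesssim1$ and $e_4\lesssim S^2$ so that the following holds. If $0\le n\le\bar n$ and $(\ref{4.1})$ holds for all $k\le n$, then
\begin{align}
Z_{n+1}-GZ_n={}&\ep\kappa\beta Z_ng_n+Z_nM_n+\partial_y(Z_nM_n')+D_n-D_{n+1}\nonumber\\
&+Z_nR_n+\partial_y(Z_nR_n')+\partial_y^2(Z_nR_n''),\label{4.3}
\end{align}
where $D_k=Z_kA_k+\partial_y(Z_kA_k')$. Here $M$ and $M'$ are sums of martingale observables, possibly depending on the landscape over a distance $CSm$ in the past, and
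\[
|M|\lesssim\alpha^2,\qquad |M'|\lesssim\alpha,\qquad A_k,A_k'\lesssim\alpha\ \ (k\le n+1),\qquad R_n\lesssim\ep^{4.03},\qquad R_n'\lesssim\ep^{2.03},\qquad R_n''\lesssim\alpha .
\]
\end{prop}

\pf By Lemma \ref{l3.2},
\[
\frac{Z_{n+1}}{Z_n}=\exp\big(\kappa(P-1)h_n+\kappa f_n+\kappa F_n-e_\ep+O_*(\alpha^5)\big),\qquad
\frac{GZ_n}{Z_n}(y)=\int G(y')\,e^{\kappa\int_0^{y'}v_n(y+t)dt}dy',
\]
and $(P-1)h_n$ is a short observable of type $(0,1)$. Expand the exponentials. Both $Z_{n+1}/Z_n-1$ and $(Z_{n+1}-GZ_n)/Z_n$ are sums of short even observables of degrees one to four, plus $-e_4\ep^4+O_*(\ep^{4.03})$.

In $(Z_{n+1}-GZ_n)/Z_n$, the part of degree one is $\kappa(P-G)h_n+\kappa f_n$. The part of type $(0,2)$ has mass
\begin{equation}\label{4.4}
\kappa m/2-\kappa^2\nu m=0 .
\end{equation}

We remove the terms $Z_nO_n$ in order of increasing degree and, within each degree, of decreasing $j$. A term is called {\it later} if it comes later in this order. Terms of degree five or more are put into $R_n$. We use four operations.

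(a) {\it Single delay.} By (\ref{3.5}), $v_{k+1}$ equals $Pv_k$ plus an observable of type $(1,0)$ plus terms of higher degree. So, up to later terms, we may assume that all delays in $O$ are equal. This does not change the mass. We then write $O_n=O_n[v]$, where $v=v_{n-r}$, and denote by $O_n[w]$ the same expression with $v$ replaced by $w$.

(b) {\it Derivatives.} If $O=\partial_yB$ for an observable $B$, then
\[
Z_nO_n=\partial_y(Z_nB_n)-\kappa Z_nv_nB_n .
\]
The last term is later. We call $B$ a {\it flux} and keep it for Step 4. Note that $F(y+a)-F(y)=\partial_y\int_0^aF(y+t)\,dt$. Thus, replacing $y$ by $y+a(\lambda)$ in the integrand of (\ref{3.4}) changes $O$ by such a derivative, at the cost of one moment.

(c) {\it Differences.} For an observable $A_n=A_n[v_{n-r}]$ put $A^\circ_{n+1}=A_{n+1}[Pv_{n-r}]$. Then
\[
Z_n(A_n-A^\circ_{n+1})=Z_nA_n-Z_{n+1}A_{n+1}+Z_n(A_{n+1}-A^\circ_{n+1})+(Z_{n+1}-Z_n)A_{n+1}.
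\]
We use this only when $A_n$ is $\cF_n$-measurable. By (\ref{3.5}), the last two terms are then $Z_n$ times observables that are later than $A$, up to remainders.

(d) {\it Centred terms.} Let $O$ be centred, with a single delay. Taking conditional expectations of the coefficients $X_\lambda$, set
\[
A_n=\sum_{s\ge0}\E[O_{n+s}\mid\cF_n][P^sv],\qquad
M_n=\sum_{s\ge0}\big(\E[O_{n+s}\mid\cF_{n+1}]-\E[O_{n+s}\mid\cF_n]\big)[P^sv].
\]
By independence, only boundedly many terms are nonzero. Moreover $O_n=M_n+A_n-A^\circ_{n+1}$, and $M$ is a martingale observable. Then (c) applies.

Operations (a), (c) and (d) preserve parity and bounds of the form $\|\cdot\|_r\lesssim1$. In (b), if $O$ is even we may replace $B$ by its odd part. So all the terms that remain to be removed are even, and all fluxes are odd.

{\it Step 1: Degree one.} The symbol of $P-G$ is $O(l^4)$. Hence $\kappa(P-G)h_n=\partial_y^2R_n''$, where $R''$ and $\partial_yR''$ are short, of type $(0,1)$ and of mass zero. We have
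\[
Z_n\partial_y^2R''_n=\partial_y^2(Z_nR''_n)-\kappa\partial_y(Z_nv_nR''_n)-\kappa Z_nv_n\partial_yR''_n .
\]
This produces a flux of degree two and a term of type $(0,2)$ with mass zero.

By (b), $\kappa f_n$ may be replaced by $\ep\kappa\int k(x-nm)\xi(x,y)\,dx$, at the cost of a flux of type $(1,0)$. Here $k$ is supported in $[-m/10,11m/10]$, and $\sum_nk(\cdot-nm)=\beta$ because $\cB_m1=\beta$. Apply (d). The integrand in the definition of $g_n$ vanishes for $x<(n+2)m-r_0$, and for larger $x$ we have $\sum_{s\ge0}k(x-(n+s)m)=\beta$. So the martingale part is exactly $\ep\kappa\beta g_n$. All later terms that come from $f_n$ have $i\ge1$.

{\it Step 2: Degree two.} By (\ref{4.4}) and Step 1, the term of type $(0,2)$ has mass zero. By (a) and (b), we may write it as $\int v(y)v(y+a)\,dK_1(a)$, with $K_1$ even and of mass zero. Thus $\hat K_1(l)=O(l^2)$. Define $K_2$ by
\[
\hat K_2=\frac{\hat K_1}{1-e^{-2m\Lambda}}=\hat K_1+\frac{\hat K_1}{l^2}\cdot\frac{l^2e^{-2m\Lambda}}{1-e^{-2m\Lambda}} .
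\]
The last product is a Schwartz function with seminorms $\lesssim1$. So $A[v]=\int v(y)v(y+a)\,dK_2(a)$ is short and even. Modulo derivatives as in (b), $A[v]-A[Pv]$ has the kernel $K_2-P^2K_2=K_1$. Hence (b) and (c) remove this term.

Terms of type $(1,1)$ are centred, and (d) removes them. The term of type $(2,0)$ is a constant plus a centred term. In degree two, $e_2$ appears only through the summand $-e_2\ep^2$. We choose $e_2$ so that the constant vanishes, and apply (d). All observables produced so far are short.

{\it Step 3: Degree three.} By (a) and (b), the term of type $(0,3)$ may be written as
\[
O[v]=\int v(y+y_1)v(y+y_2)v(y+y_3)\,dK_3,
\]
where $K_3$ is supported in $\{y_1+y_2+y_3=0\}$ and is invariant under permutations. Hence its first moments vanish. Since $O$ is even, we may also take $K_3$ odd under $(y_k)\mapsto(-y_k)$, and then its moments of orders zero and two vanish.

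The kernel of $v\mapsto O[P^sv]$ is $K_3*(P^s)^{\otimes3}$. Taylor's formula to third order therefore gives $\|O[P^s\,\cdot\,]\|_1\lesssim(1+s)^{-1}$. Put $s_0=\lceil\ep^{-2}\rceil$ and $A[v]=\sum_{s<s_0}O[P^sv]$. Then
\[
\|A\|_1\lesssim1,\qquad O_n=A_n-A^\circ_{n+1}+O_*(\ep^2\alpha^3),
\]
and (c) applies. The new terms need not be short, but they satisfy $\|\cdot\|_1\lesssim1$.

Terms of type $(1,2)$ are removed by (d), and so are the centred parts of the terms of type $(2,1)$. What remains of type $(2,1)$ is $\ep^2\int v(y+a)\,dK(a)$. It has mass zero by parity, so it equals $\partial_yB$ with $\|B\|_0\lesssim1$, and (b) applies. For type $(3,0)$ we choose $e_3$ to cancel the constant, and apply (d).

{\it Step 4: Degree four and the fluxes.} Apart from $-e_4\ep^4$, the remaining terms have degree four and satisfy $\|\cdot\|_0\lesssim1$. By (\ref{4.1}) and (\ref{4.2}), each factor $v_{n-r}$ equals $\Gamma^S_{n-r}+O_*(\ep^{1.04})$. Replacing every factor in this way costs $O_*(\alpha^3\ep^{1.04})$, which is put into $R_n$.

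Now $\Gamma^S$ is an observable of type $(1,0)$, except that it depends on the landscape over a distance $CSm$ in the past. It satisfies $\|\Gamma^S\|_0\lesssim\sum_{k\le S}k^{-1/2}\lesssim S^{1/2}$. We are thus left with a term of type $(4,0)$ and norm $\lesssim S^2$. Choose $e_4$ to cancel its mean and apply (d), where the sums now have at most $CS$ terms. This gives $|M|,|A|\lesssim S^3\ep^4$. Since $j=0$, we have $A^\circ=A$. The only new term is $(Z_{n+1}-Z_n)A_{n+1}=Z_nO_*(\alpha S^3\ep^4)$, and it is put into $R_n$.

Finally we treat the fluxes, working inside the derivative $\partial_y$. The flux of degree one has type $(1,0)$. Operation (d) turns it into contributions to $M'$ and $A'$, and into odd fluxes of higher degree. Fluxes of degree at least three are put into $R_n'$. In those of degree two we replace each factor $v$ by $\Gamma^S$, at the cost $O_*(\alpha\ep^{1.04})$. The result is an odd term of type $(2,0)$ and norm $\lesssim S$, and its mean is zero by parity. Operation (d) gives $|M'|,|A'|\lesssim S^2\ep^2$, and a contribution $O_*(\alpha S^2\ep^2)$ to $R_n'$. This proves (\ref{4.3}). \eop

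Put $\ell=\ep^{-0.001}$ and $N=\lfloor\ep^{-4}/\ell\rfloor$. Let $n_*$ be the first $n$ at which either (\ref{4.1}) fails for $k=n$, or the following condition fails:
\begin{equation}\label{4.5}
\tfrac12\,G^{n-k}Z_k\le Z_n\le2\,G^{n-k}Z_k\qquad\text{for all $k$ with }0\le k\le n\le k+N .
\end{equation}
This is a stopping time for $(\cF_n)$.

\begin{prop}\label{p4.2}
The probability that $n_*\le\bar n$ tends to zero as $\ep\to0$.
\end{prop}

\pf Let $n\le\min\{n_*,\bar n\}$. We show that (\ref{4.1}) and (\ref{4.5}) hold at $n$, outside an event of probability $O(e^{-m/C})$. Every sub-Gaussian bound below is used with an extra factor $\sqrt m$. The quantities $v_n$, $P^Sv_n$ and $\log(Z_n/G^{n-k}Z_k)$ are Lipschitz in $y$ with constant $\lesssim\alpha$. So it suffices to consider $y$ in a grid of mesh $\ep$, and the union bound involves only polynomially many events.

{\it Step 1: The slope.} The kernel of $\partial_ye^{-t\Lambda}$ has squared $L^2$ norm at most $Ct^{-3/2}$ for $t\ge1$. Hence (C1) gives
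\[
\Gamma_n^s\lesssim\ep,\qquad P^S\Gamma_n^s\lesssim\ep S^{-1/4}\le\ep^{1.05}.
\]
For $n\le0$, take $s=3S$ in (\ref{4.2}); then $v_{n-s}=0$. This proves (\ref{4.1}), with the better bound $P^Sv_n\lesssim\ep^{1.05}$. For $n>0$, take $s=S$ and use (\ref{4.1}) at $n-S$. This gives $\|v_n\|_\infty\le\alpha$.

Since $\partial_yZ_n=\kappa v_nZ_n$ and the kernel of $P^S-G^S$ has $L^1$ norm at most $C/S$, we also have
\begin{equation}\label{4.6}
\partial_yG^SZ_n=\kappa Z_n\big(P^Sv_n+O_*(S^{1/2}\alpha^2+\alpha/S)\big).
\end{equation}

{\it Step 2: Duhamel's formula.} Let $0\le k<n\le k+N$ and $\bar Z_j=G^{j-k}Z_k$. For $Q=G$ or $Q=\partial_yG^S$ we have
\[
QZ_n-Q\bar Z_n=\sum_{j=k}^{n-1}QG^{n-1-j}(Z_{j+1}-GZ_j),
\]
and we insert (\ref{4.3}).

For $j\le n$, condition (\ref{4.5}) and Lemma \ref{l3.2} give $|\log Z_j|\le C\ell$, and $Z_j\le3\bar Z_j$ if $j\ge k$. We may therefore discard the part $|y|\ge\ell\sqrt{im}$ of the Gaussian kernel $G^i(y)$, with a relative error $O(e^{-\ell^2/C})$. The rest is supported in less than one period, and there
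\[
|\partial_y^rG^i|\le C(\ell/\sqrt i)^rG^i\qquad(r\le4).
\]
Also $|\partial_y\log\bar Z_j|\le\kappa\alpha$, so $\bar Z_j$ and $\bar Z_{j'}$ are comparable when $|j-j'|\le S+1$. Up to the discarded error, it follows that for bounded $F$ and $|i+j-n|\le S+1$,
\[
|\partial_y^rG^i(Z_jF)|\le C(\ell/\sqrt i)^r\|F\|_\infty\bar Z_n .
\]
Sum the terms $D_j-D_{j+1}$ by parts, using $G-1=m\nu\int_0^1\partial_y^2G^t\,dt$. Divided by $\bar Z_n$, the total contribution of $D,R,R',R''$ is then
\begin{align*}
&\lesssim N\ep^{4.03}+\ell N^{1/2}\ep^{2.03}+\ell^3\alpha\lesssim\ep^{0.02}&&\text{for }Q=G,\\
&\lesssim\ell N^{1/2}\ep^{4.03}+\ell^2\ep^{2.03}+\ell^4\alpha S^{-1/2}\lesssim\ep^{1.09}&&\text{for }Q=\partial_yG^S .
\end{align*}

For the martingale terms we use the $\cF_j$-measurable weights
\[
w_j=1_{\{j<n_*\}}\,\partial_y^rG^i(y-\cdot)\,Z_j/\bar Z_n(y).
\]
We have $Z_j\le CG^{j-k+1}Z_k$. The product $G^i(y-y')G^{i'}(y'-y'')$ equals $G^{i+i'}(y-y'')$ times a Gaussian density in $y'$, with variance $2\nu m\,ii'/(i+i')$. So Minkowski's inequality gives
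\[
\|w_j\|_{L^2}^2\le C(\ell^2/i)^r\big(i^{-1/2}+(j-k+1)^{-1/2}\big).
\]
By (C2) and (C3), the contribution of $g,M,M'$, divided by $\bar Z_n$, is
\begin{align*}
&\lesssim\ep N^{1/4}+\alpha\ell\lesssim\ell^{-1/4}&&\text{for }Q=G,\\
&\lesssim\ep\ell S^{-1/4}+\alpha\ell^2S^{-3/4}\lesssim\ep^{1.049}&&\text{for }Q=\partial_yG^S .
\end{align*}

{\it Step 3: Conclusion.} We have $GZ_n=(1+o(1))Z_n$ and $G\bar Z_n=(1+o(1))\bar Z_n$. Hence the case $Q=G$ proves (\ref{4.5}).

For $Q=\partial_yG^S$, choose $k=\max\{n-N,0\}$. If $k=n-N$, then $Q\bar Z_n\lesssim\ell N^{-1/2}\bar Z_n$. If $k=0$, then Step 1 and (\ref{4.6}) give $QZ_0\lesssim\ep^{1.05}Z_0$, so $Q\bar Z_n\lesssim\ep^{1.05}\bar Z_n$. In both cases $QZ_n\lesssim\ep^{1.049}Z_n$. By (\ref{4.6}), $\|P^Sv_n\|_\infty\le\ep^{1.04}$. \eop

\section{The limit of the spreading front}

We use the following characterization of (\ref{1.3}); see \cite[Proposition 4.11]{BG}. Let $\cZ$ be a continuous random field on $[0,X]\times\R$ with $\cZ(0,\cdot)=1$ and $\sup\E\cZ^2<\infty$. Suppose that for every $\varphi\in C_c^\infty(\R)$,
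\[
\langle\cZ(s),\varphi\rangle-\langle1,\varphi\rangle-\nu\int_0^s\langle\cZ(s'),\varphi''\rangle\,ds'
\]
is a martingale with quadratic variation $(\kappa\beta\sigma)^2\int_0^s\langle\cZ(s')^2,\varphi^2\rangle\,ds'$. Then $\cZ$ has the law of the solution of (\ref{1.3}).

\begin{theo}\label{th5.1}
Assume {\bf(H)}, and let $\mu>0$. There are deterministic numbers $c_\ep=c+O(\ep^{3/2})$ such that the arrival time for $(\ref{1.1})$ satisfies
\[
c\Big(\frac{\ep^{-4}s}{c_\ep}-\tau_\ep(\ep^{-4}s,\ep^{-2}Y)\Big)\ \longrightarrow\ 2\nu\log\cZ(s,Y)\qquad(\ep\to0)
\]
in law, for the topology of locally uniform convergence on $[0,\infty)\times\R$. Here $\cZ$ solves $(\ref{1.3})$, and $\nu,\beta$ are given by $(\ref{1.2})$.
\end{theo}

\pf Fix $X>0$. We use the variables $s=\ep^4mn$ and $Y=\ep^2y$, and interpolate linearly in $s$.

{\it Step 1: Tightness.} Define
\[
\tilde Z_n=1+\ep\kappa\beta\sum_{0\le j<n}1_{\{j<n_*\}}\,G^{n-j}(Z_jg_j).
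\]
For $r\ge2$, let $z_n$ be the supremum, over $0\le j\le n$ and all $y$, of the $L^r$ norm of the random variable $1_{\{j\le n_*\}}Z_j(y)$. It is finite by (\ref{4.5}). The $L^2$ norm of the kernel $G^i$ is $C(im)^{-1/4}$. So (C3) and the inequalities of Burkholder and Minkowski give
\[
\|\tilde Z_n(y)\|_{L^r}^2\le C+C\sum_{j<n}\frac{\ep^4m}{(\ep^4m(n-j))^{1/2}}\,z_j^2 .
\]
Now apply Duhamel's formula to (\ref{4.3}), with $k=0$ and $Q=G$. We have $Z_0=1+O_*(S\alpha)$ and $GZ_n=(1+O_*(\alpha))Z_n$, and the kernel $\partial_y^aG^i$ has $L^1$ norm at most $Ci^{-a/2}$. Using (C2) for $M$ and $M'$, we obtain
\begin{equation}\label{5.1}
\|1_{\{n\le n_*\}}(Z_n-\tilde Z_n)(y)\|_{L^r}\lesssim\big(S\alpha+\bar n\ep^{4.03}+\bar n^{1/2}\ep^{2.03}+\bar n^{1/4}\alpha^2\big)z_n\lesssim\ep^{0.03}z_n .
\end{equation}
The singular Gronwall inequality now gives $z_{\bar n}\le C_r$. The same martingale estimate, applied to differences of Gaussian kernels, gives at grid times
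\[
\|\tilde Z(s,Y)-\tilde Z(s',Y')\|_{L^r}\le C_r\big(|s-s'|^{1/4}+|Y-Y'|^{1/2}\big).
\]
Hence $\tilde Z$ is tight in $C([0,X]\times\R)$. Take $r$ large in (\ref{5.1}) and use a union bound over $n$ and integer $y$. Together with Proposition \ref{p4.2} and $|\partial_y\log Z_n|\le\kappa\alpha$, this shows that $Z-\tilde Z\to0$ in probability, uniformly on compact sets of $(s,Y)$.

{\it Step 2: Identification of the limit.} Let $\varphi\in C_c^\infty(\R)$ and $\varphi_\ep(y)=\ep^2\varphi(\ep^2y)$. Then
\[
\langle\tilde Z_n,\varphi_\ep\rangle-\langle1,\varphi_\ep\rangle-\sum_{j<n}\langle\tilde Z_j,(G-1)\varphi_\ep\rangle
=\ep\kappa\beta\sum_{j<n}1_{\{j<n_*\}}\langle Z_jg_j,G\varphi_\ep\rangle
\]
is a martingale. In the rescaled variables, $(G-1)/(\ep^4m)$ converges to $\nu\partial_Y^2$ on test functions.

Given $\cF_j$, the values $g_j(y)$ and $g_j(y')$ are independent when $y$ and $y'$ are more than $2r_0$ apart on the cylinder. Furthermore, $g_j(y)$ differs by $O(1)$ from the integral of $\xi(x,y)$ over $(j+2)m+r_0<x<(j+3)m-r_0$, and that integral is independent of $\cF_j$. So for $|y-y'|\le2r_0$,
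\[
\E[g_j(y)g_j(y')\mid\cF_j]=m\int_\R\E[\xi(0,y)\xi(x,y')]\,dx+O(\sqrt m).
\]
For such $y,y'$ and $j<n_*$, we also have $Z_j(y')=(1+O(\alpha))Z_j(y)$. The predictable quadratic variation of the martingale is therefore
\[
(\kappa\beta\sigma)^2\sum_{j<n}\ep^4m\,1_{\{j<n_*\}}\int Z_j(\ep^{-2}Y)^2\varphi(Y)^2\,dY+o(1)
\]
in $L^1$. All moments are bounded, so the martingale properties pass to the limit. Every limit point of $Z$ thus has the law of $\cZ$. Since $\cZ$ is continuous and positive, $\log Z\to\log\cZ$ in law, locally uniformly.

{\it Step 3: Return to the free boundary.} Suppose that $n_*>\bar n$. By Lemma \ref{l3.1}, $\nabla H=O_*(\alpha)$ in $C^{J-1}(\R^2)$, and $H\lesssim S\alpha$ for $x\le1$. By (\ref{3.1}) and (\ref{3.3}), the equation $(\partial_x+\Lambda)H=\cN(\nabla H,\ep\xi)$ holds in $C^{J_0}(D)$ up to $O_*(\alpha^5)$. The periodic and the original landscapes coincide for $|y|<L/2-r_0$. By the locality of $\cN$, the same estimate holds for the original landscape.

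Proposition \ref{p2.1} now gives $c\tau_\ep=x-H+O(\ep^{1/4})$ for $0\le x\le X\ep^{-4}$ and $|y|\le\ep^{-4}$. For $nm\le x\le(n+1)m$,
\[
H(x,y)=2\nu\log Z_n(y)+2\nu e_\ep x/m+O_*(\alpha).
\]
Define $c_\ep$ by $c/c_\ep=1-2\nu e_\ep/m$. It does not depend on $X$, and $c_\ep-c\lesssim\ep^2$. The theorem follows from Step 2 and Proposition \ref{p4.2}. \eop

Suppose that $\sigma>0$. By \cite{QS,Vi}, there are constants $k_1\in\R$ and $k_2>0$ such that $(\mathfrak h(s,0)+k_1s)/(k_2s^{1/3})$ converges in law, as $s\to\infty$, to the GOE Tracy--Widom distribution $F_1$. Combining this with Theorem \ref{th5.1} and a diagonal argument gives the following.

\begin{cor}\label{c5.1}
Assume {\bf(H)} and $\sigma>0$. If $s_\ep\to\infty$ sufficiently slowly as $\ep\to0$, then for every $r\in\R$
\[
\mathbb P\Big(\tau_\ep(\ep^{-4}s_\ep,0)\ge\Big(\frac{\ep^{-4}}{c_\ep}+\frac{k_1}c\Big)s_\ep-\frac{k_2}c\,r\,s_\ep^{1/3}\Big)\ \longrightarrow\ F_1(r).
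\]
\end{cor}

\section{Concluding remarks}

In the settings of \cite{DLin,DGP,Wang} the front is a single point or a sphere. Theorem \ref{th5.1} shows what happens to an extended front in a weakly heterogeneous plane.

(I) Apart from the centring, the limit depends on the landscape through the one number $\sigma$, and on the population through $c$, $\nu$ and $\beta$. All three are computed from the one-dimensional semi-wave.

(II) The uncertainty in the arrival time is of order one at distance $\ep^{-4}$, and it is correlated over a length $\ep^{-2}$ along the front. Beyond this distance, in the sense of Corollary \ref{c5.1}, it grows like the cube root of the distance and is not Gaussian. By contrast, the random fronts in one dimension studied in \cite{No} obey a Gaussian invariance principle.

The result concerns the limit $\ep\to0$. It does not give the exponent $1/3$ for a fixed $\ep>0$, and we do not claim that $c_\ep$ is the exact asymptotic speed for fixed $\ep$. The growth rate here is positive and independent of time. The seasonal and sign-changing coefficients of \cite{Wang} are not covered, and neither are bounded initial ranges. With seasons, the response of the front to a patch would depend on the time of year at which the patch is reached, so the observables of Section 3 would depend on the height of the front as well as on its slope.

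\begin{thebibliography}{99}\small
\bibitem{AC} A. Adhikari, S. Chatterjee, An invariance principle for the 1D KPZ equation, Ann. Probab. 52 (2024).
\bibitem{AKQ} T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension $1+1$, Ann. Probab. 42 (2014).
\bibitem{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, Comm. Math. Phys. 183 (1997).
\bibitem{BDK} G. Bunting, Y. Du, K. Krakowski, Spreading speed revisited: analysis of a free boundary model, Netw. Heterog. Media 7 (2012).
\bibitem{DT} A. Dembo, L.-C. Tsai, Weakly asymmetric non-simple exclusion process and the Kardar--Parisi--Zhang equation, Comm. Math. Phys. 341 (2016).
\bibitem{DiB} E. DiBenedetto, Continuity of weak solutions to certain singular parabolic equations, Ann. Mat. Pura Appl. 130 (1982).
\bibitem{DDG} W. Ding, Y. Du, Z. Guo, The Stefan problem for the Fisher-KPP equation with unbounded initial range, Calc. Var. Partial Differential Equations 60 (2021); arXiv:2003.10100.
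\bibitem{DDL} W. Ding, Y. Du, X. Liang, Spreading in space-time periodic media governed by a monostable equation with free boundaries, Part 2: Spreading speed, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).
\bibitem{DGP} Y. Du, Z. Guo, R. Peng, A diffusive logistic model with a free boundary in time-periodic environment, J. Funct. Anal. 265 (2013).
\bibitem{DLin} Y. Du, Z. Lin, Spreading-vanishing dichotomy in the diffusive logistic model with a free boundary, SIAM J. Math. Anal. 42 (2010).
\bibitem{DuMa} Y. Du, Z. Ma, Semi-wave and sharp estimates of propagation for monostable free boundary problems in time-periodic environment, arXiv:2606.15657.
\bibitem{DMW} Y. Du, H. Matano, K. Wang, Regularity and asymptotic behavior of nonlinear Stefan problems, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{DMZ} Y. Du, H. Matsuzawa, M. Zhou, Spreading speed and profile for nonlinear Stefan problems in high space dimensions, J. Math. Pures Appl. 103 (2015).
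\bibitem{FM} P. C. Fife, J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, Arch. Ration. Mech. Anal. 65 (1977).
\bibitem{Go} M. I. Gordin, The central limit theorem for stationary processes, Dokl. Akad. Nauk SSSR 188 (1969).
\bibitem{HQ} M. Hairer, J. Quastel, A class of growth models rescaling to KPZ, Forum Math. Pi 6 (2018).
\bibitem{HX} M. Hairer, W. Xu, Large scale limit of interface fluctuation models, Ann. Probab. 47 (2019).
\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, Phys. Rev. Lett. 56 (1986).
\bibitem{Ku} Y. Kuramoto, Instability and turbulence of wavefronts in reaction-diffusion systems, Progr. Theoret. Phys. 63 (1980).
\bibitem{Liang} X. Liang, Semi-wave solutions of KPP-Fisher equations with free boundaries in spatially almost periodic media, arXiv:1612.06501.
\bibitem{LZ} J. Lin, A. Zlato\v s, Stochastic homogenization for reaction-diffusion equations, Arch. Ration. Mech. Anal. 232 (2019).
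\bibitem{McD} C. McDiarmid, On the method of bounded differences, in: Surveys in Combinatorics, Cambridge Univ. Press, 1989.
\bibitem{Mu} C. Mueller, On the support of solutions to the heat equation with noise, Stochastics Stochastics Rep. 37 (1991).
\bibitem{No} J. Nolen, An invariance principle for random traveling waves in one dimension, SIAM J. Math. Anal. 43 (2011).
\bibitem{Pro} N. Provatas, T. Ala-Nissila, M. Grant, K. R. Elder, L. Pich\'e, Flame propagation in random media, Phys. Rev. E 51 (1995).
\bibitem{QS} J. Quastel, S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, J. Amer. Math. Soc. 36 (2023).
\bibitem{Vi} B. Vir\'ag, The heat and the landscape I, arXiv:2008.07241.
\bibitem{Wang} M. X. Wang, A diffusive logistic equation with a free boundary and sign-changing coefficient in time-periodic environment, J. Funct. Anal. 270 (2016).
\end{thebibliography}

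\end{document}
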